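\documentclass[12pt]{article}
\usepackage{amsmath} \numberwithin{equation}{section}
\usepackage{amsfonts,amssymb,amsthm}
\usepackage{cite}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}{Remark}[section]
\DeclareMathOperator{\dv}{div}
\begin{document}

\title{Finite-time gravothermal collapse of a viscous radiative gas with self-gravitation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Gravitational collapse in finite time is proved for the three-dimensional free boundary problem of a viscous, heat-conducting, radiative gas, for every adiabatic exponent $\gamma\geq 4/3$, when the heat conductivity is $\kappa_1+\kappa_2\theta^q$ with $q>26/9$. This includes the monatomic gas with the radiative law $q=3$. The data are smooth, with positive density and temperature, and the density, the temperature and the kinetic energy all become infinite. For $\gamma>4/3$ the collapse is caused by heat conduction: without it the kinetic and gravitational energies stay bounded.
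\end{abstract}

\section{Introduction}

This paper deals with the breakdown of smooth solutions in a model of a gaseous star. A viscous, radiative and reactive gas fills a moving domain $\Omega(t)\subset\mathbb R^3$ and moves under its own gravitation. Its density $\rho$, velocity $u$, temperature $\theta$ and reactant fraction $z$ obey
\begin{equation}\label{sys}
\left\{
\begin{aligned}
&\rho_t+\dv(\rho u)=0,\\
&\rho D_tu+\nabla p=\dv\mathbb S-\rho\nabla\Phi,\\
&\rho D_te+p\dv u=\dv(\kappa\nabla\theta)+\mathbb S:\nabla u+\lambda\rho\phi z^m,\\
&\rho D_tz=\dv(d\rho\nabla z)-\rho\phi z^m,\qquad y\in\Omega(t),\ t>0.
\end{aligned}
\right.
\end{equation}
Here $D_t=\partial_t+u\cdot\nabla$, $\phi=\phi(\rho,\theta)$ is an Arrhenius rate, $\lambda,d>0$, $m\geq1$, and
\[
\mathbb S=\mu(\nabla u+\nabla u^{\top})+\mu'(\dv u)I,\qquad
\Phi(y,t)=-G\int_{\Omega(t)}\frac{\rho(y',t)}{|y-y'|}\,dy',
\]
with constants $G>0$, $\mu>0$ and $2\mu+3\mu'\geq0$. The pressure, the internal energy and the heat conductivity are
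\begin{equation}\label{state}
p=R\rho\theta+\frac a3\theta^4,\qquad e=C_v\theta+a\frac{\theta^4}{\rho},\qquad
\kappa=\kappa_1+\kappa_2\frac{\theta^q}{\rho^{\,l}},
\end{equation}
where $R,C_v,\kappa_1,\kappa_2>0$ and $a,q,l\geq0$. The usual choices are $l=0$ and $l=1$, and $a=0$ gives the ideal gas. The adiabatic exponent is $\gamma=1+R/C_v$. The boundary moves with the gas, is insulated, and carries a constant outer pressure $p_e\geq 0$:
\begin{equation}\label{bc}
(\mathbb S-pI)\mathbf n=-p_e\mathbf n,\qquad \partial_{\mathbf n}\theta=\partial_{\mathbf n}z=0\qquad\text{on }\partial\Omega(t).
\end{equation}
Initially,
\begin{equation}\label{ic}
(\rho,u,\theta,z)|_{t=0}=(\rho_0,u_0,\theta_0,z_0)\qquad\text{in }\Omega(0)=\Omega_0 .
\end{equation}

In one dimension, large smooth solutions of this model are global. After the work of Ducomet and Zlotnik \cite{DZ}, Umehara and Tani \cite{UT1} solved the self-gravitating free boundary problem for $4\leq q\leq16$. Qin and Yao \cite{QY} reached all conductivities comparable to $1+\theta^q$, $q\geq0$, under a growth condition on $\phi$. Global spherically symmetric flows are also known when the centre is removed, either over a rigid core \cite{UT2,U} or outside a ball \cite{LWZ}. In all these works a large $q$ makes the estimates easier. In three dimensions, global weak solutions were constructed in \cite{DF,DT,FN} with radiative conductivity, typically $\kappa\sim1+\theta^3$. There the pressure has an additional cold part which grows faster than $\rho^{4/3}$ and controls the gravitational energy.

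For inviscid isentropic stars the exponent $\gamma=4/3$ is a threshold. Collapsing solutions were found by Goldreich and Weber \cite{GW} for $\gamma=4/3$, and by Guo, Had\v zi\'c, Jang and Schrecker \cite{GHJ,GHJ2,GHJS} for $1\leq\gamma<4/3$. For $\gamma>4/3$ the internal energy dominates the gravitational energy and mass cannot concentrate \cite{DLYY}. Alexander, Had\v zi\'c and Schrecker \cite{AHS} obtained inviscid, non-conducting collapse for certain $\gamma>4/3$, with a pressure that vanishes at the centre. Without gravitation, implosion of a viscous gas was proved by Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS}, see also \cite{BCG}, and recently by Gu and Huang \cite{GH} with constant heat conductivity. These implosions follow a profile of the Euler equations, the dissipative terms are of lower order, and the kinetic energy is bounded.

These results leave open whether a star governed by \eqref{sys}--\eqref{ic}, with no core and with the physical values $\gamma=5/3$ and $q=3$, exists for all time. We show that it need not. We construct smooth solutions with positive density and temperature whose kinetic and gravitational energies diverge in finite time, for every $\gamma\geq4/3$. Hence the energy bound from which the global theories above start is itself false for this problem. To our knowledge this is the first proof that heat conduction produces gravitational collapse in the Navier--Stokes--Fourier--Poisson system. The phenomenon is a dynamical counterpart of the gravothermal catastrophe of Lynden-Bell and Wood \cite{LW}, in which a core that loses heat contracts and becomes hotter.

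The mechanism is as follows, say for $l=0$. At time $\tau$ before the singularity, a freely falling core has radius $L\approx\tau^{2/3}$, density $\tau^{-2}$ and squared speed $\tau^{-2/3}$. Adiabatic compression would give $\theta\approx\tau^{-2(\gamma-1)}$, which stops the fall if $\gamma>4/3$. Conduction, however, removes heat as fast as it is produced once $\theta^q\approx\rho L^2/\tau=\tau^{-5/3}$. For $q>5/2$ this temperature is too low to resist gravity.

In this regime the energy equation is not a perturbation of the adiabatic one. Compression, transport and nonlinear diffusion have the same size, and the expelled heat, whose total amount may diverge, must be kept near the centre. The main new step is a pair of explicit barriers which determine $\theta$ up to constants on all scales, with no need for a temperature profile (Lemma \ref{barrier}). It is combined with a high-order estimate that tolerates diffusion of leading order (Lemma \ref{energy}). The free-fall background with a flat centre is taken from \cite{GHJ}. The pairing of sharp low-order estimates with a crude high-order estimate, whose loss does not depend on the number of derivatives, comes from Fournodavlos, Rodnianski and Speck \cite{FRS}. The unstable modes are removed by the usual topological argument, as in \cite{MZ,MRRS}.

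Section 2 gives the Lagrangian form of the problem and the theorem, and Section 3 contains the proof. The Appendix treats the local theory and the gas without heat conduction.

\section{Main Result}

We take $z_0=0$, a star whose fuel is exhausted. Then $z\equiv0$ for every rate $\phi$, and only the first three equations of \eqref{sys} remain. All solutions below are spherically symmetric. For such flows $\nabla u$ is symmetric and $\dv\mathbb S=\nu\Delta u=\nu\nabla\dv u$, with $\nu=2\mu+\mu'>0$. Put
\[
\sigma=\log\rho,\qquad\vartheta=\log\theta,\qquad g=\nabla\Phi,\qquad Q=\mathbb S:\nabla u\geq0,
\]
\[
e_\theta=C_v+\frac{4a\theta^3}{\rho},\qquad \Gamma=\frac1{e_\theta}\Big(R+\frac{4a\theta^3}{3\rho}\Big).
\]
The system becomes
\begin{subequations}\label{log}
\begin{align}
&D_t\sigma+\dv u=0,\label{loga}\\
&D_tu+g=F:=-R\theta\nabla\sigma-e_\theta\Gamma\theta\nabla\vartheta+\nu\rho^{-1}\Delta u,\label{logb}\\
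&D_t\vartheta+\Gamma\dv u=\frac{\dv(\kappa\nabla\theta)+Q}{\rho e_\theta\theta}.\label{logc}
\end{align}
\end{subequations}
The radial field $F$ has the form $F=fy$, and on a ball centred at the origin
\begin{equation}\label{division}
f(y)=\int_0^1w^2(\dv F)(wy)\,dw .
\end{equation}

Let $\rho_*=1/(6\pi G)$. We label the particles by $x\in\mathbb R^3$ so that the sphere with label $r=|x|$ encloses the mass $\frac{4\pi}3\rho_*r^3$. The star is then a fixed ball $\{r<r_1\}$, and the particle $x$ is located at $y=X(x,t)=\chi(x,t)x$. We have
\begin{equation}\label{lag}
\rho=\frac{\rho_*}{\chi^2(r\chi)_r},\qquad u=\chi_tx,\qquad g=\frac{2x}{9\chi^2},\qquad
\chi_{tt}=-\frac2{9\chi^2}+f\chi .
\end{equation}
A function keeps its name in both sets of variables. The symbol $\nabla$ refers to $y$ and $\nabla_x$ to $x$. A subscript $t$ on $\chi$, and on the quantities built from it below, is taken at fixed $x$.

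A state $(\rho,u,\theta)$ on a ball $\Omega_0$ is called \emph{admissible} if it is spherically symmetric, belongs to $C^\infty(\overline\Omega_0)$, has $\rho,\theta>0$ on $\overline\Omega_0$, and satisfies \eqref{bc}. Fix $\alpha=1/2$. By a \emph{classical solution} we mean a spherically symmetric solution with $\chi,(r\chi)_r,\theta>0$ and $(u,\theta)\in C^{2+\alpha,1+\alpha/2}$ in the variables $(x,t)$, on compact time intervals. An admissible state generates a unique local classical solution, which is $C^\infty$ away from the free boundary (Lemmas \ref{local} and \ref{interior}).

\begin{theorem}\label{thm}
Let $\gamma\geq4/3$, and suppose that for some even integer $n\geq8$
\begin{equation}\label{cond}
q>\frac{(5+6l)n-6}{2n-6}\qquad\text{and}\qquad q>\frac{(2+6l)n-6}{9}.
\end{equation}
Set
\[
c=\frac23+\frac1n,\qquad b=\frac{(5+6l)n-6}{3nq}.
\]
Let $(\rho^\flat,u^\flat,\theta^\flat)$ be any admissible state on a ball $\Omega_0$, and let $\varepsilon>0$. Then there are $T\in(0,\varepsilon)$ and an admissible state $(\rho_0,u_0,\theta_0)$ on $\Omega_0$, of the same mass and equal to $(\rho^\flat,u^\flat,\theta^\flat)$ for $|y|\geq\varepsilon$, with the following properties. The classical solution of \eqref{sys}--\eqref{ic} with $z_0=0$ exists on $[0,T)$, and
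\begin{gather}
\lim_{t\to T}(T-t)^2\rho(0,t)=\frac1{6\pi G},\label{r1}\\
\rho\asymp\big(T-t+|y|^{1/c}\big)^{-2},\qquad \theta\asymp\big(T-t+|y|^{1/c}\big)^{-b}\qquad\text{in }\Omega(t),\label{r2}\\
\int_{\Omega(t)}\rho|u|^2dy\ \asymp\ -\int_{\Omega(t)}\rho\Phi\,dy\ \asymp\ (T-t)^{\frac5n-\frac23}\longrightarrow\infty .\label{r3}
\end{gather}
Here $\asymp$ means that the quotient lies between two positive constants independent of $(y,t)$.
\end{theorem}

\begin{remark}
For $l=0$, condition \eqref{cond} holds with $n=16$ for all $q>26/9$. For the law $l=1$ of \cite{UT1,UT2,LWZ} it holds with $n=8$ for all $q>41/5$. If $l=0$, $q=3$ and $n=16$, the central temperature grows like $(T-t)^{-37/72}$ and the kinetic energy like $(T-t)^{-17/48}$, whatever the value of $\gamma\geq 4/3$.
\end{remark}

\begin{remark}
If $\gamma>4/3$ and $\kappa=0$, both integrals in \eqref{r3} are bounded in terms of the data, uniformly in time (Lemma \ref{nocond}). The collapse is therefore due to heat conduction. By \eqref{r3}, the solution has no continuation past $T$ in any class with locally bounded kinetic energy.
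\end{remark}

\begin{remark}
The data are large near the centre and are found by tuning $n/2+1$ parameters. We do not claim that they form an open set. For $l=0$ the heuristic argument of Section 1 suggests the range $q>5/2$, and the interval $5/2<q\leq26/9$ is not settled here.
\end{remark}

\section{Proof of Theorem \ref{thm}}

The proof consists of a priori estimates for solutions close to a free fall, followed by a choice of the data. For $0\leq t<T$ put
\[
\tau=T-t,\qquad h=\tau+r^n,\qquad s=\frac{r^n}h\in[0,1),\qquad J=1+\frac{2n}3s .
\]
The function $\chi=h^{2/3}$ solves the last equation of \eqref{lag} with $f=0$, and $D_th=-1$. We write
\[
\chi=h^{2/3}(1+\eta).
\]
The local length, speed and inverse Mach number are
\[
L=h^c,\qquad U=L/h,\qquad \zeta=h^{-b/2}/U=h^{1-c-b/2}.
\]
With $\omega=3-2c$, the definition of $b$ reads
\begin{equation}\label{balance}
qb=\omega+2l .
\end{equation}
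The first inequality in \eqref{cond} says that $b<2-2c$. In particular $b<2/3\leq2(\gamma-1)$. Fix $\delta$ with
\[
0<5\delta<\min\{1/n,\ 2-2c-b\}.
\]
The second inequality in \eqref{cond} allows us to fix $b_1,b_2>0$ with
\begin{equation}\label{b12}
b_1+cb_2=b,\qquad qb_1<1,\qquad (q+1)b_2<1+2l/c .
\end{equation}
Indeed, equality in the last condition would give $qb_1=1-\frac3n+\frac{c+2l}{q+1}$, which lies in $(0,1)$ by \eqref{cond}, and we decrease $b_2$ slightly.

We shall choose large numbers $A,P,N$ and then small numbers $r_0$ and $T\leq r_0^n$, in this order. Constants $C$ depend only on the physical parameters and the exponents just fixed. Constants $C_A$ may also depend on $A$, constants $C_N$ on $A,P,N$, and constants $C_*$ on $A,P,N,r_0$ and the given state. None of them depends on $T$, or on the parameters $\xi$ and $t_1$ introduced below. We write $o(1)$ for a quantity bounded by $C_N$ times a positive power of $r_0$. Every positive power of $h$ is $o(1)$ for $r\leq8r_0$.

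We use the pointwise norms
\[
[w]_k=\sum_{j\leq k}h^{j/n}|\nabla_x^jw| .
\]
Since $n$ is even, $h$ is smooth and $[h^\beta]_k\leq C(k,\beta)h^\beta$. Moreover $[vw]_k\leq C(k)[v]_k[w]_k$.

\medskip
\noindent\emph{The data.} Let $\xi=(\xi_0,\dots,\xi_{n/2})$ with $|\xi|\leq1$. At $t=0$ define
\begin{equation}\label{data}
\begin{gathered}
\eta_\xi=\frac3{5h}\sum_{i=0}^{n/2}\xi_iT^{1+3\delta-2i/n}r^{2i},\\
X^\xi=h^{2/3}(1+\eta_\xi)x,\qquad u^\xi=-\tfrac13h^{-1/3}(2-\eta_\xi)x,\qquad\theta^\xi=h^{-b}.
\end{gathered}
\end{equation}
Then $[\eta_\xi]_k\leq C(k)T^{3\delta}$ for every $k$. Let $(X^\flat,u^\flat,\theta^\flat)$ be the Lagrangian form of the given state. Take a smooth nonincreasing function $\varphi(r)$, equal to $1$ for $r\leq7r_0$ and to $0$ for $r\geq8r_0$, and put
\[
(X_0,u_0,\theta_0)=\varphi\,(X^\xi,u^\xi,\theta^\xi)+(1-\varphi)(X^\flat,u^\flat,\theta^\flat).
\]
For small $r_0$, both $|X^\xi|$ and $|X^\flat|$ have positive $r$-derivative on $r\leq8r_0$, and $|X^\xi|\leq|X^\flat|$ there. Hence $\partial_r|X_0|$ is at least the smaller of these two derivatives, and $X_0$ is a smooth diffeomorphism onto $\Omega_0$. It defines an admissible state with the given mass, which agrees with the given state for $|y|\geq\varepsilon$ if $r_0$ is small. On $\{r\geq r_0\}$ all derivatives of the data, and the positive lower bounds of $\chi,(r\chi)_r,\theta$, are controlled independently of $T$ and $\xi$. On $\{r\leq7r_0\}$ we have $\eta=h\eta_t=\eta_\xi$ at $t=0$.

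In Lemmas \ref{geometry}--\ref{modes} we assume that the solution exists on $[0,t_1]$, $t_1<T$, and satisfies
\begin{equation}\label{boot}
[\eta]_{n+1}+[h\eta_t]_{n+1}\leq h^{2\delta},\qquad[\vartheta+b\log h]_2\leq A\qquad\text{for }r\leq5r_0 .
\end{equation}
It is understood that $r_0$, and then $T$, are small enough. For $j\geq1$ we introduce the normalized derivatives
\[
\hat\sigma_j=L^j|\nabla^j\sigma|,\quad\hat\vartheta_j=L^j|\nabla^j\vartheta|,\quad
\hat u_j=\frac{L^j}U|\nabla^ju|,\quad\hat g_j=\frac{hL^j}U|\nabla^jg| ,
\]
where $\nabla^j$ is the full tensor of derivatives with its Euclidean norm.

The first lemma describes the geometry of the core.

\begin{lemma}\label{geometry}
For $r\leq5r_0$ one has
\begin{gather}
h^2\rho=\rho_*J^{-1}+o(1),\qquad -y\cdot\nabla\sigma\geq2nsJ^{-1}-o(1),\label{g1}\\
h\dv u=-1-J^{-1}+o(1),\qquad h\nabla u\geq-cI,\qquad u\cdot y\leq0,\label{g2}\\
C^{-1}[w]_k\leq\sum_{j\leq k}L^j|\nabla^jw|\leq C[w]_k\qquad(k\leq n+1),\label{g3}\\
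|u|+h|g|\leq CU,\qquad\hat\sigma_j+\hat u_j+\hat g_j\leq C,\qquad\hat\vartheta_j\leq C_A\qquad(j=1,2).\label{g4}
\end{gather}
There is also $\varsigma=1/C$ with the following property. Let $(y_0,t_0)$ be a point with $r\leq ir_0$, $i\in\{3,4\}$, and let $h_0,L_0$ be the values of $h,L$ there. Then $r<(i+1)r_0$ and $h_0/2\leq h\leq2h_0$ in the cylinder
\begin{equation}\label{cyl}
|y-y_0|\leq\varsigma L_0,\qquad\max\{0,t_0-\varsigma h_0\}\leq t\leq t_0 .
\end{equation}
\end{lemma}

\begin{proof}
The eigenvalues of $\nabla_xX$ are $\chi$, twice, and
\[
(r\chi)_r=h^{2/3}\big(J(1+\eta)+x\cdot\nabla_x\eta\big).
\]
The eigenvalues of $\nabla u$ are their logarithmic time derivatives. As $hD_ts=s$, the eigenvalues of $h\nabla u$ are $-\frac23+o(1)$, twice, and $\frac13-J^{-1}+o(1)$. This proves \eqref{g2}, because $c>2/3$ and $J\geq1$. Formula \eqref{g1} follows from \eqref{lag} and
\[
y\cdot\nabla=(J^{-1}+o(1))\,r\partial_r,\qquad r\partial_r\log h=ns,\qquad \partial_rJ\geq0 .
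\]
Next, $[X]_{n+1}\leq CL$ and $|(\nabla_xX)^{-1}|\leq Ch^{1/n}/L$, so the chain rule gives \eqref{g3}. Then \eqref{g4} follows from \eqref{lag} and \eqref{boot}. Finally, as functions of $(y,t)$,
\[
L|\nabla x|+h|\partial_tx|\leq Ch^{1/n}\leq Cr_0,\qquad L|\nabla h|+h|\partial_th|\leq Ch,
\]
which yields the last assertion.
\end{proof}

Let $K=\kappa/(\rho e_\theta)$ be the thermal diffusivity. Since $\theta^3/\rho\leq C_Ah^{2-3b}=o(1)$, we obtain from \eqref{balance} and \eqref{boot} that, for $r\leq5r_0$,
\begin{equation}\label{coef}
\begin{gathered}
e_\theta=C_v+o(1),\qquad\Gamma=\gamma-1+o(1),\\
C_A^{-1}\leq\frac{\theta}{\zeta^2U^2}\leq C_A,\qquad C_A^{-1}\leq\frac{hK}{L^2}\leq C_A,\qquad
C^{-1}h^\omega\leq\frac{\nu h}{\rho L^2}\leq Ch^\omega .
\end{gathered}
\end{equation}
Note that $h^{\omega}=\zeta^2h^{1+b}$.

Away from the centre the solution hardly changes before time $T$.

\begin{lemma}\label{outer}
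On $\{2r_0\leq r\leq r_1\}\times[0,t_1]$, the $C^{2+\alpha,1+\alpha/2}$ norm of $(u,\theta)$ and the reciprocals of $\chi,(r\chi)_r,\theta$ are at most $C_*$. On $\{3r_0\leq r\leq6r_0\}\times[0,t_1]$, all derivatives of $X,u,\theta$ of order at most $N+n+2$ are bounded by $C_*$. Consequently
\begin{equation}\label{frozen}
[\eta]_{n+1}+[h\eta_t]_{n+1}+[\vartheta+b\log h]_2\leq C_*T^{3\delta}\qquad\text{for }3r_0\leq r\leq5r_0 .
\end{equation}
\end{lemma}

\begin{proof}
In the shell $r_0<r<5r_0$ we have $h\geq r_0^n$. By \eqref{g4} and \eqref{log}, the functions $\sigma,u,\vartheta$ have two space derivatives and one time derivative bounded by $C_*$ there. By interpolation their gradients are bounded in $C^{\alpha,\alpha/2}$. Lemma \ref{interior} now bounds the traces of $u,\theta$ on $r=2r_0$ in $C^2[0,t_1]$ by $C_*$. Extend these traces to $[0,1]$ with a comparable norm, and use them as Dirichlet data in Lemma \ref{local} for the shell $2r_0<r<r_1$. The resulting existence time does not depend on $T$, so we may take $T$ below it. Uniqueness gives the first assertion, and a second use of Lemma \ref{interior} gives the second one. Integration in time from \eqref{data} gives \eqref{frozen}.
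\end{proof}

We come to the central estimate. Its constants do not depend on $A$.

\begin{lemma}\label{barrier}
For $r\leq5r_0$ one has $C^{-1}h^{-b}\leq\theta\leq Ch^{-b}$.
\end{lemma}

\begin{proof}
For a positive function $\Theta$ set
\[
\mathcal L[\Theta]=hD_t\log\Theta+\Gamma h\dv u-h\,\frac{\dv(\kappa(\rho,\Theta)\nabla\Theta)+Q}{\rho e_\theta\Theta},
\]
where $\rho,u,e_\theta,\Gamma,Q$ are those of the solution. Then $\mathcal L[\theta]=0$. If
\begin{equation}\label{symbol}
L|\nabla\log\Theta|+L^2|\nabla^2\log\Theta|\leq C,
\end{equation}
then \eqref{balance}, \eqref{g1} and \eqref{g4} give
\begin{equation}\label{diff}
h\,\frac{|\dv(\kappa(\rho,\Theta)\nabla\Theta)|}{\rho e_\theta\Theta}\leq Ch^\omega+C(h^b\Theta)^q ,
\end{equation}
where the two terms come from $\kappa_1$ and $\kappa_2$ respectively.

\emph{Lower barrier.} Let
\[
\underline\theta=\varepsilon_1h^{-b}\exp\Big(-\frac{2n}3(\gamma-1)s\Big).
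\]
It satisfies \eqref{symbol}, and $hD_t\log\underline\theta=b-\frac{2n}3(\gamma-1)s$. By \eqref{g2}, $h\dv u\leq-2+\frac{2n}3s+o(1)$. Since $Q\geq0$,
\[
\mathcal L[\underline\theta]\leq b-2(\gamma-1)+C\varepsilon_1^q+o(1)<0
\]
for a fixed small $\varepsilon_1<1/2$.

\emph{Upper barrier.} Let $\tilde L=(D\tau^{2c}+|y|^2)^{1/2}$ with a constant $D\geq1$, and let $b_3=(q+1)b_2$. A computation gives
\[
-\dv\big(\rho^{-l}\nabla\tilde L^{-b_3}\big)=b_3\rho^{-l}\tilde L^{-b_3-2}\,\mathcal B,\qquad
\mathcal B=3-(b_3+2)\frac{|y|^2}{\tilde L^2}-l\,y\cdot\nabla\sigma .
\]
By \eqref{g1}, $\mathcal B\geq1-b_3+2nlsJ^{-1}-o(1)$. At $s=1$ we have $2nsJ^{-1}=2/c$. Thus \eqref{b12} provides $s_1<1$, independent of $D$, such that $\mathcal B\geq1/C$ for $s\geq s_1$. For $s\leq s_1$ we have $|y|\leq C\tau^c$, and we fix $D$ so large that $(b_3+2)|y|^2\leq\tilde L^2$ there. Then $\mathcal B\geq2-o(1)$ for $s\leq s_1$. Since $|y|\asymp s^{1/n}L$ and $\tau^c=(1-s)^cL$, we conclude that
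\begin{equation}\label{super}
C^{-1}L\leq\tilde L\leq CL,\qquad-\dv\big(\rho^{-l}\nabla\tilde L^{-b_3}\big)\geq C^{-1}\rho^{-l}\tilde L^{-b_3-2}.
\end{equation}
Also $D_t\tilde L\leq0$, because $u\cdot y\leq0$.

Next fix a smooth function $\psi$ on $[0,\infty)$ with $\psi(0)>0$, $\frac12\leq\psi'\leq1$, and $\psi(w)=w$ for $w\geq1$. Then $\psi(w)\geq w\geq w\psi'(w)$. For $\varepsilon_0\in(0,1)$ put
\[
\tilde\tau=\varepsilon_0h\,\psi(w),\qquad w=\frac\tau{\varepsilon_0h}.
\]
We have $\tilde\tau=\tau$ where $\tau\geq\varepsilon_0h$, and $\psi(0)\varepsilon_0h\leq\tilde\tau\leq\varepsilon_0h$ elsewhere. Moreover
\[
-D_t\tilde\tau=\psi'+\varepsilon_0(\psi-w\psi')\geq\tfrac12 .
\]
The upper barrier is
\[
\overline\theta=M\,\tilde\tau^{-b_1}\tilde L^{-b_2}.
\]
It satisfies \eqref{symbol} with a constant independent of $M$ and $\varepsilon_0$, since $\tilde\tau$ depends on $y$ only where $w\leq1$. By \eqref{b12} and \eqref{super},
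\[
C^{-1}M\Big(\frac h{\tilde\tau}\Big)^{b_1}\leq h^b\overline\theta\leq CM\Big(\frac h{\tilde\tau}\Big)^{b_1},\qquad
hD_t\log\overline\theta\geq\frac{b_1h}{2\tilde\tau}.
\]
As $\tilde\tau\leq h$, we have $h^b\overline\theta>2$ for large $M$. The terms of $\mathcal L[\overline\theta]$ that contain $\dv u$ and $Q$ are then bounded by $C$.

Where $\tau>\varepsilon_0h$, the factor $\tilde\tau$ does not depend on $y$. Hence \eqref{super} and \eqref{balance} yield
\[
\mathcal L[\overline\theta]\geq C^{-1}h\rho^{-1-l}\,\overline\theta^{\,q}L^{-2}-C\geq C^{-1}M^q-C .
\]
We fix $M$, independently of $\varepsilon_0$, so that this is positive. Where $\tau\leq\varepsilon_0h$, we use \eqref{diff} and find
\[
\mathcal L[\overline\theta]\geq\frac{b_1}{2\varepsilon_0}-C-CM^q\varepsilon_0^{-qb_1}.
\]
Because $qb_1<1$, this is positive for a fixed small $\varepsilon_0$. With these choices $\overline\theta\leq Ch^{-b}$.

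\emph{Comparison.} By \eqref{data} and \eqref{frozen}, $\frac12\leq h^b\theta\leq2$ at $t=0$ and on $r=5r_0$. So $\underline\theta<\theta<\overline\theta$ there. At a first point of contact of $\theta$ with $\overline\theta$, the two functions would have the same gradient, with $D_t\theta\geq D_t\overline\theta$ and $\Delta\theta\leq\Delta\overline\theta$. This gives $0=\mathcal L[\theta]\geq\mathcal L[\overline\theta]>0$, which is impossible. Contact with $\underline\theta$ is excluded in the same way.
\end{proof}

We recall three local estimates for bounded solutions of uniformly parabolic equations with bounded coefficients; see \cite[Chapters III, IV]{LSU} and \cite[Chapters IV, VI]{Li}.
\begin{itemize}
\item[(P1)] If $\partial_tw-\dv(\mathsf a\nabla w+\mathsf f)=\mathsf f_0$ with $\mathsf f,\mathsf f_0$ bounded, then $w$ is H\"older continuous.
\item[(P2)] If in addition $\mathsf a$ and $\mathsf f$ are H\"older continuous, so is $\nabla w$.
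\item[(P3)] If $\mathsf a$ and $\partial_tw-\mathsf a:\nabla^2w$ belong to $C^{\beta,\beta/2}$, $0<\beta<1$, then $w\in C^{2+\beta,1+\beta/2}$.
\end{itemize}
Each comes with a bound on a smaller cylinder, which holds down to the initial time if the initial value is bounded in $C^3$.

\begin{lemma}\label{temp}
There is $A_0$, independent of $A$, such that $[\vartheta+b\log h]_2\leq A_0$ for $r\leq5r_0$.
\end{lemma}

\begin{proof}
By \eqref{frozen} it is enough to consider a point $(y_0,t_0)$ with $r\leq3r_0$. In the cylinder \eqref{cyl} use the variables $y'=(y-y_0)/L_0$, $t'=(t-t_0)/h_0$ and the unknowns
\[
\rho'=h_0^2\rho,\qquad u'=h_0u/L_0,\qquad\theta'=h_0^b\theta .
\]
By \eqref{g1} and Lemma \ref{barrier}, $\rho'$ and $\theta'$ lie between $1/C$ and $C$. By \eqref{g4} and \eqref{coef}, $|F|\leq C_A\zeta^2U/h\leq U/h$. Hence $\rho'$ and $u'$ have two space derivatives and one time derivative bounded by $C$. In particular their gradients are bounded by $C$ in $C^{\alpha,\alpha/2}$.

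Put $a'=ah_0^{2-3b}$, $E=C_v\rho'\theta'+a'\theta'^4$ and $p'=R\rho'\theta'+a'\theta'^4/3$. By \eqref{balance}, the energy equation becomes
\[
\partial_{t'}E+\dv(Eu')+p'\dv u'
=\dv\Big(\frac{\kappa_1h_0^\omega+\kappa_2\rho'^{-l}\theta'^q}{C_v\rho'+4a'\theta'^3}\big(\nabla E-C_v\theta'\nabla\rho'\big)\Big)+h_0^{1+b}Q',
\]
where $Q'$ is the quadratic form $Q$ evaluated at $\nabla u'$. This equation is uniformly parabolic, with constants independent of $A$. If the cylinder meets $t=0$, the initial value of $E$ is bounded in $C^3$ by \eqref{data}. By (P1), $E$ and hence $\theta'$ are H\"older continuous. By (P2), so are their gradients. We expand the divergence and apply (P3) to get $|\nabla\theta'|+|\nabla^2\theta'|\leq C$ at $(y',t')=(0,0)$. The lemma follows from \eqref{g3}.
\end{proof}

We now fix $A=2A_0$. To estimate the force $F$ we need more derivatives than \eqref{boot} provides. Let $\mathcal C(t)$ be the image of $\{r<4r_0\}$ under $X(\cdot,t)$, and for $P\geq1$ put
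\[
\|w\|^2=\int_{\mathcal C(t)}h^{P-1}w^2\,dy .
\]
A \emph{monomial} is a product $\hat w^1_{j_1}\cdots\hat w^\iota_{j_\iota}$ with $w^i\in\{\sigma,u,\vartheta,g\}$ and $j_i\geq1$. Its order is $\sum j_i$. It is \emph{$k$-subordinate} if its order is at most $k+1$ and every $j_i<k$.

\begin{lemma}\label{interp}
Let $4\leq k\leq N+1$ and $\beta\in\{0,1\}$. For every $k$-subordinate monomial and every $\varepsilon'>0$,
\[
\|\zeta^\beta\hat w^1_{j_1}\cdots\hat w^\iota_{j_\iota}\|\leq\varepsilon'\sum_i\|\zeta^\beta\hat w^i_k\|+C_*(\varepsilon').
\]
\end{lemma}

\begin{proof}
Cover $\mathcal C(t)$, with bounded overlap, by balls $|y-y_0|<\varsigma L_0$ as in \eqref{cyl}. Rescale one of them to the unit ball, and normalize the functions as in the definition of $\hat w_j$. By \eqref{g4}, the first two derivatives of each rescaled function $w$ are bounded by $C_A$. The Gagliardo--Nirenberg inequality \cite{Ni}, applied to $\nabla^2w$, gives
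\[
\|\nabla^jw\|_{L^{2(k-2)/(j-2)}}\leq C_N\big(1+\|\nabla^kw\|_{L^2}\big)^{\frac{j-2}{k-2}},\qquad2<j<k .
\]
We have $\sum(j_i-2)_+\leq k-3$. This follows from $j_i<k$ if at most one $j_i$ exceeds $2$, and from $\sum j_i\leq k+1$ otherwise. By H\"older's inequality the $L^2$ norm of the product is at most $C_N(1+\sum_i\|\nabla^kw^i\|_{L^2})^{(k-3)/(k-2)}$. Now use Young's inequality, scale back and sum over the balls. On each ball the weights are constant up to factors $C_N$. The parts of the balls outside $\mathcal C(t)$ contribute at most $C_*$, by Lemma \ref{outer}.
\end{proof}

The point of the next lemma is that $P$ does not depend on $N$.

\begin{lemma}\label{energy}
There is $P=P(A)$ such that, for every $N\geq5$,
\[
\int_{\mathcal C(t)}h^P\big(\hat u_N^2+\zeta^2\hat\sigma_N^2+\zeta^2\hat\vartheta_N^2\big)dy\leq C_N,\qquad0\leq t\leq t_1 .
\]
\end{lemma}

\begin{proof}
Let $\mathcal W=h^PL^{2N}U^{-2}$ and
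\begin{align*}
\mathcal E&=\mathcal W\big(R\theta|\nabla^N\sigma|^2+|\nabla^Nu|^2+e_\theta\theta|\nabla^N\vartheta|^2\big)+h^PL^{2N-2}|\nabla^{N-1}\sigma|^2,\\
Z^2&=\|\hat u_N\|^2+\|\zeta\hat\sigma_N\|^2+\|\zeta\hat\vartheta_N\|^2+\|\hat\sigma_{N-1}\|^2 .
\end{align*}
All integrals are over $\mathcal C(t)$. By \eqref{coef}, $C_A^{-1}Z^2\leq\int\mathcal E/h\leq C_AZ^2$. When we integrate by parts, the boundary terms are at most $C_*$ by Lemma \ref{outer}, and a derivative of a weight costs a factor $C_N/L$.

Each of $\theta,\rho^{-1},e_\theta,\Gamma,K$ is a quotient of positive combinations of exponentials in $(\sigma,\vartheta)$. So its derivatives of order $j$ with respect to $(\sigma,\vartheta)$ are at most $C(j)$ times the function itself. The derivatives of $\Gamma$ of order $j\geq1$ are even at most $C(j)\theta^3/\rho=o(1)$. We write $\Pi$ for any finite sum, with coefficients $C_N$, of $N$-subordinate monomials in $\sigma,u,\vartheta$. Lemma \ref{interp} gives
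\begin{equation}\label{Pi}
\|\zeta\Pi\|\leq Z+C_* .
\end{equation}

\emph{Transport.} Let $k\in\{N-1,N\}$. The commutator $D_t\nabla^kw-\nabla^kD_tw$ contains $k$ terms in which exactly one derivative falls on $u$. By \eqref{g2}, they contribute at most $2kc\,h^{-1}|\nabla^kw|^2$ to $D_t|\nabla^kw|^2$. This is cancelled by $D_tL^{2k}=-2kc\,h^{-1}L^{2k}$. Therefore
\begin{align*}
D_t\big(L^{2k}|\nabla^kw|^2\big)\leq{}&2L^{2k}\nabla^kw\cdot\nabla^kD_tw\\
&+L^{2k}|\nabla^kw|\Big(2|\nabla^ku||\nabla w|+C_N\sum_{j=2}^{k-1}|\nabla^ju||\nabla^{k+1-j}w|\Big).
\end{align*}
Apply this to the four terms of $\mathcal E$. The products in the sum are $k$-subordinate and involve only $u$ and $w$. By \eqref{g4} and Lemma \ref{interp}, which also gives $\|\hat u_{N-1}\|\leq Z+C_*$, the second line contributes at most $C_AZ^2+C_*$. For the last term of $\mathcal E$, the first line contributes at most $C\|\hat\sigma_{N-1}\|\|\hat u_N\|$, by \eqref{loga}. Furthermore $hD_t\log h^P=-P$, while $hD_t\log U$, $hD_t\vartheta$, $hD_t\log e_\theta$ and $h\dv u$ are bounded by $C_A$, by \eqref{log}, \eqref{g4} and \eqref{coef}. Since $\mathcal C(t)$ moves with the gas, we obtain
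\begin{equation}\label{E1}
\begin{aligned}
\frac d{dt}\int\mathcal E+P\int\frac{\mathcal E}h\leq{}&C_AZ^2+C_*+2\int\mathcal W\Big(R\theta\nabla^N\sigma\cdot\nabla^ND_t\sigma\\
&+\nabla^Nu\cdot\nabla^ND_tu+e_\theta\theta\nabla^N\vartheta\cdot\nabla^ND_t\vartheta\Big).
\end{aligned}
\end{equation}
We insert \eqref{log} in the last integral and treat four groups of terms.

\emph{Pressure and compression.} The terms with $N+1$ derivatives on one factor add up to
\[
-2\int\mathcal W\theta\Big(R\dv(\nabla^N\sigma\cdot\nabla^Nu)+e_\theta\Gamma\dv(\nabla^N\vartheta\cdot\nabla^Nu)\Big),
\]
where the dots contract the $N$ derivative indices. We integrate by parts. The result, together with the commutators of $\nabla^N$ with the coefficients in \eqref{logb} and with $\Gamma$ in \eqref{logc}, is at most
\[
C_*+\int h^{P-1}\zeta^2\Big(C_N\hat u_N(\hat\sigma_N+\hat\vartheta_N+\Pi)+o(1)\,\hat\vartheta_N(\hat u_N+\hat\sigma_N+\hat\vartheta_N+\Pi)\Big).
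\]
By \eqref{Pi} and $\zeta=o(1)$, this is at most $o(1)Z^2+C_*$.

\emph{Viscosity.} We have $\rho^{-1}\Delta u=\dv(\rho^{-1}\nabla u)+\rho^{-1}\nabla\sigma\cdot\nabla u$. Apply $\nabla^N$, and in the second term leave one of the $N$ derivatives outside. This gives
\begin{gather*}
\nabla^N(\nu\rho^{-1}\Delta u)=\dv\big(\nu\rho^{-1}\nabla^{N+1}u+\mathcal R_1\big),\\
|\mathcal R_1|\leq C_Nh^2UL^{-N-1}(\hat u_N+\hat\sigma_N+\Pi).
\end{gather*}
After integration by parts, the negative term $-C^{-1}\|h^{\omega/2}\hat u_{N+1}\|^2$ absorbs every factor $\hat u_{N+1}$ by Young's inequality. Since $h^{\omega/2}=o(1)\zeta$, what remains is at most
\[
C_N\|h^{\omega/2}(\hat u_N+\hat\sigma_N+\Pi)\|^2+C_*\leq o(1)Z^2+C_* .
\]

\emph{Heat conduction and viscous heating.} The right side of \eqref{logc} equals
\[
\dv(K\nabla\vartheta)+K\nabla\log(\rho e_\theta\theta)\cdot\nabla\vartheta+\frac Q{\rho e_\theta\theta}.
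\]
As before, its $N$-th derivative can be written as $\dv(K\nabla^{N+1}\vartheta+\mathcal R_2)$. Here $\mathcal R_2$ consists of $\nabla^N(K\nabla\vartheta)-K\nabla^{N+1}\vartheta$ and of $\nabla^{N-1}$ applied to the last two terms. There is no small factor now, so the dependence on $N$ matters. A term with $\nabla^N\sigma$ or $\nabla^Nu$ arises only when all the derivatives fall on a single factor, and its Leibniz coefficient is then $1$. Hence
\[
|\mathcal R_2|\leq h^{-1}L^{1-N}\big(C_A\hat\sigma_N+C_A\hat u_N+C_N\hat\vartheta_N+\Pi\big).
\]
Integration by parts, \eqref{coef}, \eqref{Pi} and Young's inequality bound this group by
\[
-C_A^{-1}\|\zeta\hat\vartheta_{N+1}\|^2+C_N\|\zeta\hat\vartheta_N\|^2+C_AZ^2+C_* .
\]
The monomial $\hat\vartheta_N$ is $(N+1)$-subordinate. By Lemma \ref{interp}, the sum of the first two terms is at most $C_*$.

\emph{Gravitation.} This term is at most $2\|\hat u_N\|\|\hat g_N\|$. Every gradient field $v$ satisfies
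\[
|\nabla v|^2=(\dv v)^2+\dv\big(v\cdot\nabla v-v\dv v\big).
\]
Apply this to the derivatives of $g$ of order $N-1$, use $\dv g=4\pi G\rho$, and integrate with the weight $h\mathcal W$. We get
\[
\|\hat g_N\|^2\leq C\big\|h^2L^{N-1}|\nabla^{N-1}\rho|\big\|^2+C_N\|\hat g_{N-1}\|\|\hat g_N\|+C_* .
\]
The function in the first norm is at most $C\hat\sigma_{N-1}$ plus a sum, with coefficients $C_N$, of $(N-1)$-subordinate monomials in $\sigma$. The monomial $\hat g_{N-1}$ is $N$-subordinate. Lemma \ref{interp} gives $\|\hat g_N\|\leq CZ+C_*$.

Altogether, for small $r_0$, \eqref{E1} becomes
\[
\frac d{dt}\int\mathcal E+P\int\frac{\mathcal E}h\leq C_A\int\frac{\mathcal E}h+C_*,
\]
with $C_A$ independent of $P$ and $N$. Choose $P\geq C_A$. At $t=0$ all normalized derivatives of order at most $N$ are bounded by $C_N$, by \eqref{data} and the chain rule. Thus $\int\mathcal E\leq C_N+C_*T$, and we take $T$ so small that $C_*T\leq1$.
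\end{proof}

With this $P$ we fix $N$ so large that
\begin{equation}\label{N}
(P+3)(n+4)\leq\delta(2N-7).
\end{equation}
Substituting $\chi=h^{2/3}(1+\eta)$ in \eqref{lag}, we find
\begin{equation}\label{eta}
h^2\eta_{tt}-\frac43h\eta_t-\frac23\eta=H:=h^2f(1+\eta)-\frac29\big((1+\eta)^{-2}-1+2\eta\big).
\end{equation}
We can now show that pressure and viscosity are negligible in this equation.

\begin{lemma}\label{force}
For $r\leq3r_0$ one has $[H]_{n+1}\leq C_Nh^{4\delta}$.
\end{lemma}

\begin{proof}
Take a point with $r\leq3r_0$. The ball $|y-y_0|<\varsigma L_0$ lies in $\mathcal C(t)$. Rescale it as in Lemma \ref{interp}. For $w\in\{\sigma,u,\vartheta\}$, Lemma \ref{energy} gives
\[
\|\nabla^Nw\|_{L^2}^2\leq C_Nh_0^{-P-3c-(2-2c-b)}\leq C_Nh_0^{-P-3}.
\]
The Gagliardo--Nirenberg inequality for $\nabla^2w$ yields
\[
\|\nabla^jw\|_{L^\infty}\leq C_N\big(1+\|\nabla^Nw\|_{L^2}\big)^{\frac{j-2}{N-7/2}},\qquad2\leq j\leq n+4 .
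\]
By \eqref{N}, every monomial in $\sigma,u,\vartheta$ of order at most $n+4$ is therefore bounded by $C_Nh^{-\delta}$. From \eqref{logb}, \eqref{coef} and $h^\omega\leq\zeta^2\leq h^{5\delta}$ we deduce
\[
L^j|\nabla^jF|\leq C_Nh^{4\delta}\,U/h,\qquad j\leq n+2 .
\]
If $r^n\geq\tau$, then $|y|\geq L/C$ and we use $f=F\cdot y/|y|^2$. If $r^n\leq\tau$, we use \eqref{division}, noting that $\tau\leq h\leq2\tau$ on the segment from $0$ to $y$. In both cases \eqref{g3} gives $[f]_{n+1}\leq C_Nh^{4\delta-2}$. The last term of $H$ is quadratic in $\eta$, so by \eqref{boot} its norm $[\,\cdot\,]_{n+1}$ is at most $Ch^{4\delta}$.
\end{proof}

Equation \eqref{eta} is diagonalized by
\[
V=h^2\eta_t+\frac23h\eta,\qquad W=h^{-2/3}(h\eta_t-\eta).
\]
Indeed,
\begin{equation}\label{VW}
\begin{gathered}
V_t=H,\qquad W_t=h^{-5/3}H,\\
\eta=\frac35\Big(\frac Vh-h^{2/3}W\Big),\qquad h\eta_t=\frac35\frac Vh+\frac25h^{2/3}W .
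\end{gathered}
\end{equation}
Let $V_i(t)$ be the coefficient of $r^{2i}$ in the Taylor expansion of the smooth radial function $V$ at $x=0$. Define
\[
Y=(Y_0,\dots,Y_{n/2}),\qquad Y_i=\tau^{2i/n-1-3\delta}V_i .
\]
By \eqref{data}, at $t=0$ we have $W=0$, $V=\frac53h\eta_\xi$ is a polynomial of degree at most $n$, and $Y=\xi$. The vector $Y$ contains all the instability of the flow.

\begin{lemma}\label{modes}
{\rm(i)} If $t\leq t_1$ and $|Y(t)|=1$, then $\frac d{dt}|Y|^2(t)>0$.

{\rm(ii)} If $|Y|\leq1$ on $[0,t_1]$, then $[\eta]_{n+1}+[h\eta_t]_{n+1}\leq\frac12h^{2\delta}$ for $r\leq5r_0$.
\end{lemma}

\begin{proof}
By Lemma \ref{force}, $|V_i'|\leq C_N\tau^{4\delta-2i/n}$. Thus
\[
\Big|\tau Y_i'-\Big(1+3\delta-\frac{2i}n\Big)Y_i\Big|\leq C_N\tau^\delta,\qquad
\frac\tau2\frac d{dt}|Y|^2\geq3\delta|Y|^2-C_NT^\delta|Y|,
\]
and (i) follows for small $T$.

For (ii), the region $3r_0\leq r\leq5r_0$ is covered by \eqref{frozen}. Let $r\leq3r_0$ and $j\leq n+1$. We integrate \eqref{VW} in time and use $4\delta<1/n$ to obtain
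\[
|\nabla_x^jW|\leq C_Nh^{4\delta-2/3-j/n},\qquad|\nabla_x^{n+1}V|\leq C_Nh^{4\delta-1/n}\leq C_N\tau^{4\delta-1/n}.
\]
Suppose that $r^n\leq\tau$. Taylor's formula at $x=0$ and $|Y|\leq1$ give $|\nabla_x^jV|\leq C_N\tau^{1+3\delta-j/n}$, that is,
\begin{equation}\label{V}
[V]_{n+1}\leq C_Nh^{1+3\delta}.
\end{equation}
Suppose that $r^n>\tau$, and let $t'=\max\{0,T-r^n\}\leq t$. Then \eqref{V} holds at $(x,t')$, either by the previous case or by \eqref{data}. On $[t',t]$ we have $r^n\leq h\leq2r^n$, and $t-t'\leq r^n$. Integrating $V_t=H$ over this interval gives \eqref{V} at $(x,t)$ too. Now \eqref{VW} yields
\[
[\eta]_{n+1}+[h\eta_t]_{n+1}\leq C_Nh^{3\delta}=o(1)h^{2\delta}.\qedhere
\]
\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{thm}]
Fix $r_0$, and then $T<\varepsilon$, so small that all the lemmas apply and \eqref{boot} holds strictly at $t=0$. For $|\xi|\leq1$, let $t_*(\xi)$ be the supremum of those $t_1\in[0,T)$ for which the solution exists on $[0,t_1]$ and satisfies \eqref{boot} and $|Y|\leq1$ there. We claim that $t_*(\xi)=T$ for some $\xi$. Assume instead that $t_*(\xi)<T$ for all $\xi$.

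On $[0,t_*)$ we have $h\geq T-t_*>0$. By Lemmas \ref{geometry}, \ref{outer} and \ref{interior}, all the quantities that govern the existence time in Lemma \ref{local} stay controlled. So the solution continues beyond $t_*$. By Lemmas \ref{temp} and \ref{modes}(ii), both inequalities in \eqref{boot} are strict at $t_*$, and they persist for a short time. Therefore $|Y(t_*)|=1$. By Lemma \ref{modes}(i), $|Y|<1$ on $[0,t_*)$ and $|Y|>1$ just after $t_*$. In particular $t_*(\xi)=0$ when $|\xi|=1$.

By Lemma \ref{local}, the solutions with parameter near $\xi$ exist slightly beyond $t_*(\xi)$ and depend continuously on the parameter. By Lemma \ref{interior} and interpolation, the same is true of all their derivatives near $x=0$, and hence of $Y$. Since $t_*$ is the first time at which $|Y|=1$, and the crossing is strict, $t_*$ is continuous. Then $\xi\mapsto Y(t_*(\xi))$ maps the closed unit ball continuously to its boundary and fixes the boundary. This contradicts Brouwer's theorem and proves the claim.

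For the parameter so obtained, \eqref{boot} and Lemma \ref{outer} hold on $[0,T)$. At the centre $\rho=\rho_*\tau^{-2}(1+\eta)^{-3}$ and $|\eta|\leq\tau^{2\delta}$, which gives \eqref{r1}. For $r\leq5r_0$ we have $h\asymp\tau+|y|^{1/c}$ by \eqref{super}, so \eqref{r2} follows from \eqref{g1} and Lemma \ref{barrier}. For $r\geq5r_0$, all the quantities in \eqref{r2} are bounded above and below by Lemma \ref{outer}. Finally,
\[
\int_{\Omega(t)}\rho|u|^2dy=\rho_*\int_{r<r_1}r^2\chi_t^2\,dx,\qquad
-\int_{\Omega(t)}\rho\Phi\,dy=\frac49\rho_*\int_{r<r_1}\frac{r^2}\chi\,dx .
\]
The region $r\geq5r_0$ contributes a bounded amount. The rest of each integral is comparable to
\[
\int_0^{5r_0}\frac{r^4\,dr}{(\tau+r^n)^{2/3}}\asymp\tau^{\frac5n-\frac23},
\]
because $2n/3>5$. This proves \eqref{r3}.
\end{proof}

\section*{Appendix}
\setcounter{lemma}{0}
\renewcommand{\thelemma}{A.\arabic{lemma}}

The first two lemmas are of a standard kind; compare the local theory of Tani \cite{Ta}. We give the forms used above. All data and solutions are spherically symmetric, and $z=0$. By \eqref{lag}, the equations in Lagrangian variables are local, so they also make sense in a shell.

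\begin{lemma}\label{local}
Let $\mathcal O$ be the ball $\{r<r_1\}$ or a shell $\{r'<r<r_1\}$. Let $X_0,u_0,\theta_0\in C^{2+\alpha}(\overline{\mathcal O})$, with $\chi,(r\chi)_r,\theta$ initially positive. Impose \eqref{bc} on $r=r_1$ and, for a shell, Dirichlet data for $(u,\theta)$ of class $C^{1+\alpha/2}[0,1]$ on $r=r'$. Assume compatibility of order zero on $r=r_1$ and of order one on $r=r'$. Then there is a unique classical solution on some interval $[0,t_0]$, and it depends continuously on the data. The time $t_0$, the $C^{2+\alpha,1+\alpha/2}$ norm of $(u,\theta)$ and positive lower bounds for $\chi,(r\chi)_r,\theta$ depend only on $\mathcal O$ and on the norms and lower bounds of the data.
\end{lemma}

\begin{proof}
Put $w=(u,\theta)$ and $X=X_0+\int_0^tu\,dt'$. Since $\dv\mathbb S=\nu\Delta u$, each component of $w$ satisfies, in the variables $(x,t)$, a scalar equation
\[
\partial_tw_i-\mathsf a_i(\nabla_xX,\theta):\nabla_x^2w_i=\mathsf f_i(x,\chi,\nabla_xX,\nabla_x^2X,w,\nabla_xw),
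\]
with smooth $\mathsf f_i$ and smooth positive definite $\mathsf a_i$. In a ball, $\chi$ is recovered from $X$ as in \eqref{division}. On $r=r_1$, condition \eqref{bc} reads
\[
\nu\,\partial_ru=(r\chi)_r\Big((p-p_e)\frac xr-\frac{2\mu'u}{r\chi}\Big),\qquad\partial_r\theta=0 .
\]
Freeze $\mathsf a_i$ at $t=0$, move the difference to the right side, and evaluate all right sides at a given $w$. The resulting scalar linear problems have unique solutions in $C^{2+\alpha,1+\alpha/2}$. These are bounded by the $C^{\alpha,\alpha/2}$ norm of the source, the $C^{1+\alpha,(1+\alpha)/2}$ norm of the Neumann datum, and the norms of the initial and Dirichlet data \cite[Chapter IV, \S5]{LSU}. They are spherically symmetric by uniqueness.

Let $w$ range over a bounded set of $C^{2+\alpha,1+\alpha/2}$ with the given initial value. The increments from $t=0$ of $\chi,\nabla_xX,\nabla_x^2X,w,\nabla_xw$ in $C^{\alpha,\alpha/2}$, and of the Neumann datum in its norm, are Lipschitz functions of $w$. Their size and their Lipschitz constants are bounded by a constant times a positive power of $t_0$. Hence the iteration is a contraction on a large ball for small $t_0$, uniformly for data with the stated bounds. All assertions follow.
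\end{proof}

\begin{lemma}\label{interior}
Let $\mathcal O'\Subset\mathcal O\subset\{r<r_1\}$ be balls or shells centred at the origin, and let the data be smooth in $\mathcal O$. Then a classical solution on $[0,t_1]$, $t_1\leq1$, is smooth in $\mathcal O\times[0,t_1]$. Each of its derivatives is bounded on $\mathcal O'\times[0,t_1]$ in terms of $\mathcal O,\mathcal O'$, the lower bounds and finitely many derivatives of the data in $\mathcal O$, and the $C^{\alpha,\alpha/2}$ norms of $\sigma,u,\vartheta$ and their gradients on $\mathcal O\times[0,t_1]$.
\end{lemma}

\begin{proof}
The bound on $\nabla u$ keeps the eigenvalues of $\nabla_xX$ between positive constants. Let $\mathcal H^k$ be the class of functions whose $y$-derivatives of order at most $k$ are locally in $C^{\alpha,\alpha/2}$, down to $t=0$, on the region swept out by $\mathcal O$. Suppose that $\sigma,u,\vartheta\in\mathcal H^k$, which is true for $k=1$. The flow $X$ and its inverse then have the same regularity, and $g\in\mathcal H^{k-1}$ by \eqref{division} and \eqref{lag}. Applying (P3) to \eqref{logb}, \eqref{logc} and their difference quotients, we get $u,\vartheta\in\mathcal H^{k+1}$, and so $g\in\mathcal H^k$.

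For the density we use a version of Kanel's effective velocity \cite{Ka}. The field $v=\nu\nabla\sigma+\rho u$ satisfies
\[
D_tv=-\Big(\nabla u+\frac{R\rho\theta}\nu I\Big)(v-\rho u)-\rho e_\theta\Gamma\theta\nabla\vartheta-\rho g-\rho u\dv u ,
\]
because the terms $\nu\nabla\dv u$ cancel. Along particle paths this is a linear ordinary differential equation with coefficients in $\mathcal H^k$. Thus $v\in\mathcal H^k$ and $\sigma\in\mathcal H^{k+1}$. Induction on $k$, on shrinking domains, gives the bounds for the space derivatives. Those for the time derivatives follow from \eqref{log}.
\end{proof}

The last lemma adapts the classical energy argument for $\gamma>4/3$, see \cite{DLYY}, to the state equations \eqref{state}.

\begin{lemma}\label{nocond}
If $\kappa=0$ and $\gamma>4/3$, then every smooth solution satisfies
\[
\int_{\Omega(t)}\rho\big(|u|^2+e+|\Phi|\big)dy\leq C_0
\]
as long as it exists, where $C_0$ depends on the data but not on $t$.
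\end{lemma}

\begin{proof}
With $w=\theta^3/\rho$, the specific entropy is
\[
S=\frac{C_v}3\log w+\frac{4a}3w-C_v\Big(\gamma-\frac43\Big)\log\rho .
\]
Since $\rho\theta D_tS=Q\geq0$, it stays above its initial minimum. Hence $w\to\infty$ uniformly as $\rho\to\infty$. For every $\varepsilon'>0$ this gives
\[
\rho^{4/3}=\rho\theta w^{-1/3}\leq\varepsilon'\rho e+C(\varepsilon')\rho .
\]
The Hardy--Littlewood--Sobolev and H\"older inequalities give
\[
\int\rho|\Phi|\leq C\Big(\int\rho\Big)^{2/3}\int\rho^{4/3}.
\]
The mass and the energy $\int\rho(\frac12|u|^2+e+\frac12\Phi)\,dy+p_e|\Omega(t)|$ are conserved, so it remains to take $\varepsilon'$ small.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AHS}
C. Alexander, M. Had\v zi\'c and M. Schrecker, Supersonic gravitational collapse for non-isentropic gaseous stars, arXiv preprint, 2023.

\bibitem{BCG}
T. Buckmaster, G. Cao-Labora and J. G\'omez-Serrano, Smooth imploding solutions for 3D compressible fluids, Forum Math. Pi, \textbf{13} (2025) e6.

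\bibitem{DLYY}
Y. Deng, T.-P. Liu, T. Yang and Z. Yao, Solutions of Euler--Poisson equations for gaseous stars, Arch. Ration. Mech. Anal., \textbf{164} (2002) 261--285.

\bibitem{DT}
D. Donatelli and K. Trivisa, On the motion of a viscous compressible radiative-reacting gas, Comm. Math. Phys., \textbf{265} (2006) 463--491.

\bibitem{DF}
B. Ducomet and E. Feireisl, On the dynamics of gaseous stars, Arch. Ration. Mech. Anal., \textbf{174} (2004) 221--266.

\bibitem{DZ}
B. Ducomet and A. Zlotnik, Lyapunov functional method for 1D radiative and reactive viscous gas dynamics, Arch. Ration. Mech. Anal., \textbf{177} (2005) 185--229.

\bibitem{FN}
E. Feireisl and A. Novotn\'y, Singular Limits in Thermodynamics of Viscous Fluids, Birkh\"auser, Basel, 2009.

\bibitem{FRS}
G. Fournodavlos, I. Rodnianski and J. Speck, Stable Big Bang formation for Einstein's equations: the complete sub-critical regime, J. Amer. Math. Soc., \textbf{36} (2023) 827--916.

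\bibitem{GW}
P. Goldreich and S. Weber, Homologously collapsing stellar cores, Astrophys. J., \textbf{238} (1980) 991--997.

\bibitem{GH}
Y. Gu and X. Huang, Implosion for the three-dimensional full compressible Navier--Stokes equations, arXiv:2612.07259.

\bibitem{GHJ}
Y. Guo, M. Had\v zi\'c and J. Jang, Continued gravitational collapse for Newtonian stars, Arch. Ration. Mech. Anal., \textbf{239} (2021) 431--552.

\bibitem{GHJ2}
Y. Guo, M. Had\v zi\'c and J. Jang, Larson--Penston self-similar gravitational collapse, Comm. Math. Phys., \textbf{386} (2021) 1551--1601.

\bibitem{GHJS}
Y. Guo, M. Had\v zi\'c, J. Jang and M. Schrecker, Gravitational collapse for polytropic gaseous stars: self-similar solutions, Arch. Ration. Mech. Anal., \textbf{246} (2022) 957--1066.

\bibitem{Ka}
Ya.I. Kanel', On a model system of equations of one-dimensional gas motion, Differential Equations, \textbf{4} (1968) 374--380.

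\bibitem{LSU}
O.A. Lady\v zenskaja, V.A. Solonnikov and N.N. Ural'ceva, Linear and Quasi-linear Equations of Parabolic Type, Amer. Math. Soc., Providence, 1968.

\bibitem{LWZ}
Y. Liao, T. Wang and H. Zhao, Global spherical symmetric flows for a viscous radiative and reactive gas in an exterior domain with large initial data, arXiv:1801.07169.

\bibitem{Li}
G.M. Lieberman, Second Order Parabolic Differential Equations, World Scientific, Singapore, 1996.

\bibitem{LW}
D. Lynden-Bell and R. Wood, The gravo-thermal catastrophe in isothermal spheres and the onset of red-giant structure for stellar systems, Mon. Not. R. Astron. Soc., \textbf{138} (1968) 495--525.

\bibitem{MRRS}
F. Merle, P. Rapha\"el, I. Rodnianski and J. Szeftel, On the implosion of a compressible fluid I, II, Ann. of Math., \textbf{196} (2022) 567--778, 779--889.

\bibitem{MZ}
F. Merle and H. Zaag, Stability of the blow-up profile for equations of the type $u_t=\Delta u+|u|^{p-1}u$, Duke Math. J., \textbf{86} (1997) 143--195.

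\bibitem{Ni}
L. Nirenberg, On elliptic partial differential equations, Ann. Scuola Norm. Sup. Pisa, \textbf{13} (1959) 115--162.

\bibitem{QY}
X. Qin and Z. Yao, Global solutions of a radiative and reactive gas with self-gravitation for higher-order kinetics, arXiv:1110.6073.

\bibitem{Ta}
A. Tani, On the free boundary value problem for compressible viscous fluid motion, J. Math. Kyoto Univ., \textbf{21} (1981) 839--859.

\bibitem{U}
M. Umehara, Global existence of the spherically symmetric flow of a self-gravitating viscous gas, Adv. Stud. Pure Math., \textbf{64} (2015) 515--522.

\bibitem{UT1}
M. Umehara and A. Tani, Global solution to the one-dimensional equations for a self-gravitating viscous radiative and reactive gas, J. Differential Equations, \textbf{234} (2007) 439--463.

\bibitem{UT2}
M. Umehara and A. Tani, Temporally global solution to the equations for a spherically symmetric viscous radiative and reactive gas over the rigid core, Anal. Appl., \textbf{6} (2008).

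\end{thebibliography}
\end{document}
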